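\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}{Condition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\tr}{\mathsf{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title{Large Deviations for Brownian Particle Systems with Coagulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
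\maketitle

\begin{abstract}
Smoluchowski's model of coagulation is studied at the level of large deviations.
The model consists of Brownian spheres, with mass dependent radii and
diffusivities, that merge on contact. Its kinetic limit is an infinite system of
local reaction-diffusion equations. A full large deviation principle (LDP) with an
explicit rate function is proved for the cluster densities and the coagulation
fluxes, in every dimension $d\ge2$ and on every finite time interval. The result
covers Stokes--Einstein spheres in three dimensions, and the bounds match at all
paths, including those that lose mass to infinitely large clusters. As an
application, the exponential decay rate of the probability that all particles merge
into a single cluster is identified. The proof rests on a summation over
genealogies, which shows that even at the exponential scale almost all mergers take
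place between isolated pairs of bounded mass.

\medskip
\noindent{\bf AMS subject classifications:} Primary 60F10, 60K35; secondary
82C22, 35K57.

\noindent{\bf Keywords:} Large deviations, coagulating Brownian particles,
Smoluchowski equation, kinetic limit, nonlinear reaction-diffusion equations,
gelation.
\end{abstract}

\section{Introduction}

This work concerns the large deviations of the particle system that underlies
Smoluchowski's coagulation-diffusion equation
\begin{equation}\label{eq:pde}
\partial_tu_k=D_k\Delta u_k+\frac12\sum_{l=1}^{k-1}K_{l,k-l}\,u_lu_{k-l}
-\sum_{l=1}^\infty K_{kl}\,u_ku_l,\qquad k\in\N,
\end{equation}
on the unit torus $\T$ of dimension $d\ge2$. Here $u_k(t,x)$ is the density of
clusters made of $k$ monomers. The particle system goes back to \cite{Smol}. One
starts with $n$ monomers at independent positions with density $f$. A cluster of
mass $k$ is a ball of radius $\eps r_k$ whose center is a Brownian motion with
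generator $D_k\Delta$. Two clusters that touch are replaced by one cluster carrying
their total mass. The number of collisions per cluster and per unit time is of
order one when
\begin{equation}\label{eq:eps}
\eps=n^{-1/(d-2)}\quad(d\ge3),\qquad \eps=e^{-n}\quad(d=2),
\end{equation}
and the corresponding coefficients in \eqref{eq:pde} are
\begin{equation}\label{eq:K}
K_{kl}=c_d(D_k+D_l)(r_k+r_l)^{d-2},\qquad c_2=2\pi,\quad
c_d=(d-2)|S^{d-1}|\quad(d\ge3).
\end{equation}
The classical example, which is the basic model for colloids and aerosols, is that
of Stokes--Einstein spheres: $d=3$, $r_k=k^{1/3}$, $D_k=k^{-1/3}$.

We prove that the empirical densities and coagulation fluxes of this system satisfy
a full large deviation principle (Theorem \ref{thm:ldp}). Informally, the
probability that clusters of mass $k$ have density $u_k$, and that masses $k$ and
$l$ merge with flux $j_{kl}$, is $e^{-nI+o(n)}$, where
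\[
I=\int u_1(0)\log\frac{u_1(0)}f+\sum_k\iint\frac{|b_k|^2u_k}{4D_k}
+\frac12\sum_{k,l}\iint\Big(j_{kl}\log\frac{j_{kl}}{K_{kl}u_ku_l}-j_{kl}
+K_{kl}u_ku_l\Big)
\]
and $b$ is the cheapest drift that makes $u$ and $j$ compatible. There is no
restriction on the time horizon, on the cluster sizes, or on the regularity of the
path. We deduce that the probability of complete aggregation by a fixed time decays
exactly exponentially in $n$, with a rate given by $I$ (Theorem \ref{thm:agg}).

Our starting point is the paper of Budhiraja, Fan and Wu \cite{BFW}, who proved a
LDP for Brownian particles killed at a rate that depends on their empirical
measure. The reaction term in that work is nonlocal and the interaction is weak, in
the tradition of \cite{DG}. In the present model the interaction range is much
smaller than the distance between neighboring particles, and the coefficients
\eqref{eq:K} are produced by correlations at that range. Laws of large numbers in
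this regime were obtained by Lang and Nguyen \cite{LN}, Sznitman \cite{Sz}, Norris
\cite{No2}, and Hammond and Rezakhanlou \cite{HR2,HR3}; see the survey \cite{Ha}.
Equilibrium fluctuations for a planar model with fragmentation were studied in
\cite{RR}. We know of no published LDP for Brownian particles that coagulate at
short range.

Large deviations for coagulation have been studied for mean field models, in which
each pair of clusters merges at a prescribed rate of order $1/n$. The
multiplicative kernel is treated in \cite{AKP}, a LDP for spatial kernels
conditioned on bounded cluster sizes is proved in \cite{AKLP}, and pathwise bounds
are given in \cite{Sun,SS}. An action formalism for the probability of ending with
a given number of clusters is developed in \cite{RSZ}. Rate functions of the above
form are familiar from lattice reaction-diffusion models \cite{JLV,LT} and from
reaction networks \cite{PR}. In \cite{JLV,LT} the full lower bound is proved for
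concave reaction rates, which excludes the products in \eqref{eq:pde}. For kinetic
limits of Boltzmann type, see \cite{Re} for a one-dimensional model and \cite{BGSS}
for hard spheres at short times. For Kac's model the expected lower bound can fail
\cite{He}.

We follow the general scheme of \cite{KOV}, namely exponential martingales, a
superexponential replacement, and an approximation by regular paths. Three
obstacles have to be overcome. First, collisions are deterministic, so there is no
jump rate to tilt. We show (Proposition \ref{prop:key}) that, outside an event of
superexponentially small probability, almost all mergers involve two clusters of
bounded mass that were alone in a small cube a short time earlier. Such mergers are
Bernoulli trials, and these can be tilted exactly. The proof is a union bound over
all genealogies of the system, in which waiting times are weighted by mass.
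Genealogical trees are also central in \cite{AKLP}, where they enter through an
exact Gibbsian representation. Second, the rate function is not convex, and paths
of finite cost need not be bounded. We use entropy estimates (Lemma
\ref{lem:apriori}) and a decomposition of the reaction cost into convex and concave
parts. Third, paths of finite cost may send mass to infinity. To approximate them
with finitely many masses we dispose of the surplus clusters through a fast cascade
of mergers, whose cost is shown to vanish (Section \ref{sec:approx}). Uniqueness of
solutions of \eqref{eq:pde} is never used.

We consider only the torus and independent monomers as initial data. Our topology
records how much mass has escaped to very large clusters, but not how it is divided
among them. We expect that the method also applies to the soft interactions of
\cite{HR2,HR3}, but we do not pursue this.

Section \ref{sec:model} constructs the model, and Section \ref{sec:ldp} states the
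main results. The estimate on mergers is formulated in Section \ref{sec:key} and
proved in Section \ref{sec:keyproof}. Section \ref{sec:mart} develops the
martingales, exponential tightness and the replacement lemma. The upper and lower
bounds occupy Sections \ref{sec:upper} and \ref{sec:lower}, and the approximation
needed for the latter is carried out in Section \ref{sec:approx}. Theorem
\ref{thm:agg} is proved in Appendix \ref{sec:agg}.

\section{Model and notation}\label{sec:model}

Fix $d\ge2$ and $T\in(0,\infty)$, and let $\T=\R^d/\mathbb Z^d$. The symbol
$\iint$ denotes integration over $[0,T]\times\T$. We write $\|\cdot\|$ for the
total variation norm of a measure or the $L^1$ norm of a function, and
$\lan\phi,\nu\ran$ for $\int\phi\,d\nu$. Both include a summation over the masses
when these are not displayed. The heat kernel of $\Delta$ on $\T$ is $\Gamma_t$,
and $R(\cdot\|\cdot)$ is relative entropy. For $x,y\ge0$ let
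$H(x|y)=x\log(x/y)-x+y$, with $H(0|y)=y$ and $H(x|0)=\infty$ for $x>0$, and let
$\ell(z)=H(z|1)$. Recall Young's inequality
\begin{equation}\label{eq:young}
x\theta\le H(x|y)+y(e^\theta-1),\qquad\theta\in\R.
\end{equation}
Constants $C,c\in(0,\infty)$ may change from line to line and never depend on $n$,
which is always taken to be large. Real random variables $V_n$ are called
\emph{negligible} if $\frac1n\log\Pb(|V_n|>\delta)\to-\infty$ for every
$\delta>0$. The following condition is assumed throughout.

\begin{condition}\label{cond}
The function $f$ is a probability density on $\T$ and $\log f$ is bounded. There
are $c_0,C_0\in(0,\infty)$ and $\chi,q\ge0$, with $d(d-2)\chi<2$, such that for
all $k\in\N$
\[
c_0\le r_k\le C_0k^\chi,\qquad c_0k^{-q}\le D_k\le C_0 .
\]
\end{condition}

For $d=3$ any $\chi<2/3$ is allowed, and Stokes--Einstein spheres have
$\chi=q=1/3$. Let $\eps$ and $K_{kl}$ be given by \eqref{eq:eps} and \eqref{eq:K}.
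Two clusters of masses $k,l$ are \emph{in contact} if their centers are within
distance $\rho_{kl}=\eps(r_k+r_l)$. For $k,l\le n$ this is at most
$\rho_n=2C_0\eps n^\chi$. Condition \ref{cond} gives
\begin{equation}\label{eq:Kbounds}
n\rho_n^d\to0,\qquad K_{kl}\le C(k+l)^{2/3},\qquad K_{kk}\ge ck^{-q}.
\end{equation}
Clusters in contact merge at once, and the new cluster is placed at their center of
mass. Several pairs may be in contact simultaneously, for instance at time $0$ or
just after a merger. They are then merged one pair at a time, in an order given by
any fixed deterministic rule, until no contact is left.

We use the following construction. A \emph{tree} is a rooted binary tree, without
planar order, whose leaves are distinct elements of $\{1,\dots,n\}$. Its mass
$|\tr|$ is its number of leaves, and two trees are \emph{disjoint} if they have no
common leaf. Let $x_1,\dots,x_n$ be independent with density $f$, and let the
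$B_\tr$ be independent standard Brownian motions, one for each tree and independent
of the $x_i$. They generate a filtration $\{\Fc_t\}$. Each tree is given a birth
time $\sigma_\tr$ and a path
\[
X_\tr(t)=X_\tr(\sigma_\tr)+\sqrt{2D_{|\tr|}}\,\big(B_\tr(t)-B_\tr(\sigma_\tr)\big),
\qquad t\ge\sigma_\tr,
\]
as follows. For a leaf $i$ we set $\sigma_i=0$ and $X_i(0)=x_i$. If $\tr$ is
obtained by joining $\tr'$ and $\tr''$, which we call its \emph{parents}, then
$\sigma_\tr$ is the first time $t\ge\sigma_{\tr'}\vee\sigma_{\tr''}$ at which
$X_{\tr'}$ and $X_{\tr''}$ are in contact, and $X_\tr(\sigma_\tr)$ is their center
of mass at that time. The \emph{waiting time} of $\tr$ is
$W_\tr=\sigma_\tr-\sigma_{\tr'}\vee\sigma_{\tr''}$. These definitions ignore all
other particles, so disjoint trees are independent.

The particle system is obtained by driving the cluster with genealogy $\tr$ by
$B_\tr$. Since no contact survives an instant, induction shows that such a cluster,
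if it is ever formed, is formed at time $\sigma_\tr$ and follows $X_\tr$ while it
exists. A tree is \emph{realized} if it is the genealogy of a cluster formed in
$[0,T]$. It is \emph{alive} at time $t$ if this cluster is present after all
mergers at times up to and including $t$. Mergers correspond to realized trees
other than leaves, and there are fewer than $n$ of them. Distinct realized trees of
equal mass are disjoint.

\section{Large deviation principle}\label{sec:ldp}

\subsection{State space and empirical processes}

Let $\mathcal M$ be the compact space of measures $\nu=(\nu_k)$ on $\N\times\T$
with $\sum_kk\|\nu_k\|\le1$. Let $\mathcal V$ be the space of measures $J=(J_{kl})$
on $\N^2\times[0,T]\times\T$ with $J_{kl}=J_{lk}$ and $\|J\|\le2$. Both carry the
topology of weak convergence. Let $\mathcal D=\mathbb D([0,T]:\mathcal M)$, with the
Skorokhod topology, and $\mathcal X=\mathcal D\times\mathcal V$. We study
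$\pi^n=(\mu^n,J^n)\in\mathcal X$, where
\[
\mu^n(t)=\frac1n\sum_{\tr\text{ alive at }t}\delta_{(|\tr|,X_\tr(t))},\qquad
J^n=\frac1n\sum_{\text{mergers}}\big(\delta_{(k,l,t,x)}+\delta_{(l,k,t,x)}\big).
\]
In the second sum $k,l$ are the masses that merge, and $(t,x)$ is the time and
place at which the new cluster appears.

A \emph{test function} is a sequence $\phi=(\phi_k)$ of smooth functions on
$[0,T]\times\T$, finitely many of which are nonzero. For $\pi=(\mu,J)\in\mathcal X$
let
\begin{align*}
\Lambda^\phi_t(\pi)&=\lan\phi(t),\mu(t)\ran-\lan\phi(0),\mu(0)\ran
-\sum_k\int_0^t\lan\partial_s\phi_k+D_k\Delta\phi_k,\mu_k(s)\ran\,ds\\
&\qquad-\frac12\sum_{k,l}\int_{[0,t]\times\T}(\phi_{k+l}-\phi_k-\phi_l)\,dJ_{kl}.
\end{align*}
The map $\Lambda_T^\phi$ is continuous on $\mathcal X$.

\subsection{Rate function and statement of the LDP}

Let $\mathcal A$ be the set of triples $\Theta=(\mu,b,j)$ such that
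$\pi_\Theta=(\mu,j\,dt\,dx)$ belongs to $\mathcal X$, the path $\mu$ is continuous,
$\mu_1(0)$ is a probability measure, $b_k\in L^1(\mu_k(t)\,dt)$ is a vector field,
and
\begin{equation}\label{eq:skel}
\partial_t\mu_k=D_k\Delta\mu_k-\nabla\cdot(b_k\mu_k)+\frac12\sum_{l<k}j_{l,k-l}
-\sum_lj_{kl}.
\end{equation}
The last requirement means that
$\Lambda_t^\phi(\pi_\Theta)=\int_0^t\lan b\cdot\nabla\phi,\mu(s)\ran\,ds$ for all
$t$ and all test functions. Integrating \eqref{eq:skel} and summing over $k$ gives
\begin{equation}\label{eq:number}
\|\mu(t)\|=1-\frac12\sum_{k,l}\int_0^t\!\!\int j_{kl}.
\end{equation}
Let $u_k(t)$ be the density of the absolutely continuous part of $\mu_k(t)$, and
define
\begin{equation}\label{eq:cost}
\Jc(\Theta)=R(\mu_1(0)\|f)+\sum_k\frac1{4D_k}\int_0^T\lan|b_k|^2,\mu_k(t)\ran\,dt
+\frac12\sum_{k,l}\iint H(j_{kl}\,|\,K_{kl}u_ku_l).
\end{equation}
The next lemma shows, among other things, that there is no singular part when the
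cost is finite.

\begin{lemma}\label{lem:apriori}
Let $\Theta\in\mathcal A$ and $\Jc(\Theta)<\infty$. Then:

{\rm(a)} $\mu_k(t)=u_k(t)\,dx$ for all $k,t$, and
$\sum_{k,l}\iint K_{kl}u_ku_l<\infty$;

{\rm(b)} $j_{kl}\log^+j_{kl}$ and $j_{kl}\log^+u_k$ are integrable for all $k,l$;

{\rm(c)} $\displaystyle\sum_{k,l}\iint j_{kl}\Big(\log(k+l)+\log\frac T{T-t}\Big)<\infty$.
\end{lemma}

\begin{proof}
The sum in (a) is finite by \eqref{eq:young} with $\theta=-1$. Set
\[
g_k^+=\tfrac12\sum_{l<k}j_{l,k-l},\quad g_k^-=\sum_lj_{kl},\quad
\gamma_k=k^{-3},\quad y_k=\log(1+u_k/\gamma_k).
\]
We show by induction on $k$ that $g_k^+\in L\log L$, that $\mu_k(t)$ is absolutely
continuous, and that
\begin{equation}\label{eq:ent}
\iint g_k^-y_k\le C\one_{\{k=1\}}+\frac1{4D_k}\int_0^T\lan|b_k|^2,\mu_k\ran\,dt
+\iint g_k^+y_k<\infty.
\end{equation}
Note that $g_1^+=0$, and that
\begin{equation}\label{eq:jlogj}
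j_{lm}\log^+j_{lm}\le H(j_{lm}|K_{lm}u_lu_m)+j_{lm}(1+\log^+K_{lm}+y_l+y_m).
\end{equation}
Thus \eqref{eq:ent} for all smaller indices gives $g_k^+\in L\log L$. Let
$\Phi(v)=(v+\gamma_k)\log(1+v/\gamma_k)-v\ge0$, so that
$\Phi'(v)=\log(1+v/\gamma_k)$ and $\Phi''(v)\le1/v$. Denote convolution with
$\Gamma_\delta$ by a superscript $\delta$, and put $v=\mu_k^\delta$ and
$w=(b_k\mu_k)^\delta$. Then
\begin{align*}
\frac d{dt}\int\Phi(v)&=\int\Phi''(v)\big(w\cdot\nabla v-D_k|\nabla v|^2\big)
+\int\Phi'(v)\big(g_k^{+,\delta}-g_k^{-,\delta}\big)\\
&\le\frac{\lan|b_k|^2,\mu_k\ran}{4D_k}
+\int\Phi'(v)\big(g_k^{+,\delta}-g_k^{-,\delta}\big).
\end{align*}
By \eqref{eq:young} and Jensen's inequality,
$0\le\Phi'(v)g_k^{+,\delta}\le\ell(g_k^+)^\delta+v/\gamma_k$. Also
$u_1(0)\in L\log L$, and $\mu_k(0)=0$ for $k\ge2$. Hence $\int\Phi(v)$ is bounded
in $t$ and $\delta$, so $\mu_k(t)$ is absolutely continuous. The upper bound for
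$\Phi'(v)g_k^{+,\delta}$ now converges in $L^1$ as $\delta\to0$. Dominated
convergence and Fatou's lemma give \eqref{eq:ent}. Together with \eqref{eq:jlogj}
this proves (a) and (b).

For (c), fix $L$ and let $y_k^L=y_k\one_{\{k\le L\}}$ and
$\theta_{kl}=y^L_{k+l}-y_k^L-y_l^L$. Summing \eqref{eq:ent} over $k\le L$ gives
$-\sum_{k,l}\iint j_{kl}\theta_{kl}\le C$, with $C$ independent of $L$. If $k\le l$
and $k\le L$, then
\[
u_ku_le^{\theta_{kl}}\le\gamma_k(\gamma_l+8u_{k+l}+u_l),
\]
as one sees by considering the cases $k+l\le L$, $l\le L<k+l$ and $l>L$. Let
$\omega_{kl}=\frac13\log(k+l)+\frac12\log\frac T{T-t}$. By \eqref{eq:Kbounds},
$K_{kl}e^{\omega_{kl}}\le Cl(T-t)^{-1/2}$ for $k\le l$. Apply \eqref{eq:young} with
$\theta=\omega_{kl}+\theta_{kl}$ to obtain
\[
\sum_{k\wedge l\le L}\iint j_{kl}\,\omega_{kl}\le C+2\Jc(\Theta)
+C\sum_{k\le l}\iint\frac{\gamma_k\,l\,(\gamma_l+8u_{k+l}+u_l)}{\sqrt{T-t}}.
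\]
The right side is finite, since $\sum_ll\|u_l(t)\|\le1$, and it does not depend on
$L$.
\end{proof}

Define $I:\mathcal X\to[0,\infty]$ by
\begin{equation}\label{eq:rate}
I(\pi)=\inf\{\Jc(\Theta):\Theta\in\mathcal A,\ \pi_\Theta=\pi\},
\end{equation}
with $\inf\emptyset=\infty$. Our main result is the following.

\begin{theorem}\label{thm:ldp}
Under Condition \ref{cond}, the function $I$ has compact level sets, and
$\{\pi^n\}$ satisfies a LDP in $\mathcal X$ with speed $n$ and rate function $I$.
\end{theorem}

\begin{remark}
The zeros of $I$ are exactly the weak solutions of \eqref{eq:pde} in $\mathcal X$
that start from monomers with density $f$ and have flux $j_{kl}=K_{kl}u_ku_l$. So
$\pi^n$ is exponentially concentrated near this set. By the contraction principle,
$\{\mu^n\}$ satisfies a LDP in $\mathcal D$ with rate function $\inf_JI(\mu,J)$.
\end{remark}

The second theorem concerns the most extreme form of gelation. It applies in
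particular to Stokes--Einstein spheres.

\begin{theorem}\label{thm:agg}
Assume Condition \ref{cond} with $q<1$. Then
\[
\lim_{n\to\infty}\frac1n\log\Pb(\text{only one cluster is left at time }T)
=-\inf\{I(\mu,J):\mu(T)=0\},
\]
and the infimum is finite, strictly positive and attained.
\end{theorem}

For $\pi\in\mathcal X$, with $G$ ranging over the open neighborhoods of $\pi$, let
\[
I^-(\pi)=-\inf_G\limsup_n\frac1n\log\Pb(\pi^n\in G),\qquad
I^+(\pi)=-\inf_G\liminf_n\frac1n\log\Pb(\pi^n\in G).
\]
These functions are lower semicontinuous and $I^-\le I^+$. By \cite[Theorem 4.1.11
and Lemma 1.2.18]{DZ}, Theorem \ref{thm:ldp} follows from three facts: exponential
tightness of $\{\pi^n\}$ (Lemma \ref{lem:tight}), the \emph{upper bound} $I^-\ge I$
(Section \ref{sec:upper}), and the \emph{lower bound} $I^+\le I$ (Section
\ref{sec:lower}).

\section{A general estimate on mergers}\label{sec:key}

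Fix $L\in\N$ and $a\in(0,1/2)$. Divide $\T$ into cubes of side
$\eta=1/\lceil(n/a)^{1/d}\rceil$. Divide $(0,T]$ into \emph{steps} $(t_m,t_{m+1}]$,
where $t_m=m\tau$ and $\tau=T/\lceil T/(a\eta^2)\rceil$. Thus $n\eta^d\le a$,
$n\eta^d\to a$ and $\tau/\eta^2\to a$. Two points are \emph{adjacent} if they lie
in the same cube and are at least $a\eta$ apart. Two disjoint trees born by time
$t_m$ \emph{succeed} in step $m$ if
\begin{itemize}
\item their positions at time $t_m$ are adjacent,
\item their paths come into contact during the step, and
\item neither path moves farther than $\tau^{1/3}$ from its position at $t_m$
during the step.
\end{itemize}
Let $p_{kl}(x,y)$ be the probability of success for masses $k,l$ and positions
$x,y$. Let $W_{kl}$ be the first contact time of two independent Brownian motions
on $\T$, with generators $D_k\Delta$ and $D_l\Delta$, whose initial difference is
uniform. The next lemma is a form of the classical asymptotics for the Wiener
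sausage \cite{Sp}.

\begin{lemma}\label{lem:pair}
{\rm(a)} There is a constant $C$ such that, for $k+l\le n$ and $1\le\lambda\le n$,
\[
\Eb e^{-\lambda W_{kl}}\le C\Big(\rho_n^d+\frac{(k+l)^{2/3}}{n\lambda}\Big).
\]
{\rm(b)} There are numbers $K^a_{kl}\le K_{kl}$, with $K^a_{kl}\to K_{kl}$ as
$a\to0$, such that for fixed $k,l,a$ and every cube $\square$, as $n\to\infty$,
\[
\Pb(W_{kl}\le\tau)\le(K_{kl}+o(1))\frac\tau n,\qquad p_{kl}\le C\tau,\qquad
\int_{\square\times\square}p_{kl}=(K^a_{kl}+o(1))\frac{\eta^d\tau}n .
\]
\end{lemma}

\begin{proof}
Consider Brownian motion in $\R^d$ with generator $D\Delta$, heat kernel $g_t$ and
resolvent kernel $G_\lambda(|z|)=\int_0^\infty e^{-\lambda t}g_t(z)\,dt$. Let
$S_\rho$ be the hitting time of the closed ball of radius $\rho$ about the origin.
By the strong Markov property and radial symmetry,
$\Eb_ze^{-\lambda S_\rho}=G_\lambda(|z|)/G_\lambda(\rho)$ for $|z|\ge\rho$. Hence
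\begin{equation}\label{eq:laplace}
\int_{\R^d}\Eb_ze^{-\lambda S_\rho}\,dz\le C\rho^d+\frac1{\lambda G_\lambda(\rho)}.
\end{equation}
Projection onto $\T$ does not increase the volume of a sausage. So, for
$D=D_k+D_l$ and $\rho=\rho_{kl}$,
\begin{equation}\label{eq:proj}
\Pb(W_{kl}\le t)\le\int_{\R^d}\Pb_z(S_\rho\le t)\,dz.
\end{equation}
By a time change the right side increases with $D$, so for (a) we may take
$D=2C_0$. If $d=2$, then $G_\lambda(\rho)\ge c\log(1/(\sqrt\lambda\rho))\ge cn$. If
$d\ge3$ and $\lambda\rho^2\le1$, then $G_\lambda(\rho)\ge c\rho^{2-d}$. If $d\ge3$
and $\lambda\rho^2>1$, we first decrease $\lambda$ to $\rho^{-2}$. In each case (a)
follows from \eqref{eq:laplace}, since $(d-2)\chi\le2/3$.

Let $\operatorname{cap}(\rho)=c_dD\rho^{d-2}$ for $d\ge3$, and
$\operatorname{cap}(\rho)=2\pi D/\log(1/\rho)$ for $d=2$. For each $\lambda>0$ we
have $G_\lambda(\rho)\operatorname{cap}(\rho)\to1$ as $\rho\to0$. The continuity
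theorem for Laplace transforms \cite[XIII.1]{Fe} gives
\begin{equation}\label{eq:hit}
\frac{\Pb_z(S_\rho\le t)}{\operatorname{cap}(\rho)}\to\int_0^tg_r(z)\,dr,\qquad
\frac1{\operatorname{cap}(\rho)}\int\Pb_z(S_\rho\le t)\,dz\to t.
\end{equation}
By monotonicity in $t$ and $|z|$, the convergence is locally uniform in $t>0$ and
$z\ne0$. Take $D=D_k+D_l$ and rescale space by $\eta$ and time by $\eta^2$. Then
$\operatorname{cap}(\rho_{kl}/\eta)\sim K_{kl}\eta^{2-d}/n$, and the third
condition for success fails with probability at most $Ce^{-c\tau^{-1/3}}$. Thus
\eqref{eq:proj} and \eqref{eq:hit} give (b), with
\[
K^a_{kl}=\frac{K_{kl}}a\int_0^a\int_{[0,1]^d\times[0,1]^d}g_r(x-y)
\one_{\{|x-y|\ge a\}}\,dx\,dy\,dr .
\]
This tends to $K_{kl}$ as $a\to0$, because $a\ll\sqrt a\ll1$.
\end{proof}

Call a tree \emph{small} if its mass is at most $L$. An \emph{isolated pair} of
step $m$ consists of two small trees that are alive and adjacent at time $t_m$, and
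whose cube contains no other small tree alive at that time. The index $\alpha$ runs
over the isolated pairs of all steps. Let $Y_\alpha$ be the indicator that the pair
succeeds, and let $p_\alpha\le C\tau$ be its probability of success. Given
$\Fc_{t_m}$, the variables $Y_\alpha$ of step $m$ are independent Bernoulli
variables with means $p_\alpha$, and there are at most $n$ of them.

A merger is \emph{good} if the new cluster is small and its parents form an
isolated pair that succeeds in the step containing the merger. Let $N^n=N^n(L,a)$
be the number of mergers that are not good. It includes all mergers at time $0$.

For a symmetric bounded continuous function $\psi=(\psi_{kl}(t,x))$, write
$\psi_\alpha=\psi_{kl}(t_m,x_\alpha)$, where $k,l$ are the masses of the pair, $m$
is its step and $x_\alpha$ is the center of its cube. If $Y_\alpha=1$, then at
least one member of the pair merges during the step. Either the result is a good
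merger of the pair, or a member takes part in a merger that is not good. Each
merger involves at most two isolated pairs of its step. Therefore, with a
deterministic $o(1)$,
\begin{equation}\label{eq:flux}
\Big|\frac12\lan\psi,J^n\ran-\frac1n\sum_\alpha\psi_\alpha Y_\alpha\Big|
\le3\|\psi\|_\infty\frac{N^n}n+o(1).
\end{equation}
The following estimate is proved in Section \ref{sec:keyproof}.

\begin{proposition}\label{prop:key}
For all $\delta,M>0$ there is $L_0$ such that, for every $L\ge L_0$ and all
sufficiently small $a$,
\[
\limsup_{n\to\infty}\frac1n\log\Pb\big(N^n(L,a)\ge\delta n\big)\le-M.
\]
\end{proposition}

\section{Exponential martingales and tightness properties}\label{sec:mart}

Let $\xi=(\xi_k(t,x))_{k\le L}$ be continuous vector fields, and set $\xi_k=0$ for
$k>L$. Define
\[
M_t^\xi=\frac1n\sum_\tr\int_0^t\one_{\{\tr\text{ alive at }s\}}\,
\xi_{|\tr|}(s,X_\tr(s))\cdot dX_\tr(s).
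\]
By Proposition \ref{prop:key}, the number of mergers at time $0$, divided by $n$,
is negligible. A new cluster is within distance $\rho_n$ of its parents. It\^o's
formula therefore shows that, for every test function $\phi$,
\begin{equation}\label{eq:ito}
\sup_{t\le T}\big|\Lambda_t^\phi(\pi^n)-M_t^{\nabla\phi}\big|\quad\text{is negligible.}
\end{equation}

\begin{lemma}\label{lem:tight}
The sequence $\{\pi^n\}$ is exponentially tight. For every test function $\phi$
that does not depend on time, and every $\delta>0$,
\begin{equation}\label{eq:modulus}
\lim_{h\to0}\limsup_n\frac1n\log\Pb\Big(\sup_{|t-s|\le h}
|\lan\phi,\mu^n(t)-\mu^n(s)\ran|>\delta\Big)=-\infty.
\end{equation}
In particular, $I^-(\mu,J)=\infty$ unless $\mu$ is continuous.
\end{lemma}

\begin{proof}
The quadratic variation of $M^{\nabla\phi}$ grows at rate at most $C/n$, so this
martingale satisfies the analogue of \eqref{eq:modulus}. The number of mergers in
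an interval of length $2h$ is at most $N^n$ plus the number of successful isolated
pairs in the steps that meet the interval. The latter is dominated by a binomial
variable with mean at most $C_{L,a}nh$. Choose $L$ and $a$ by Proposition
\ref{prop:key}, cover $[0,T]$ by $O(1/h)$ such intervals, and let $h\to0$. With
\eqref{eq:ito} this gives \eqref{eq:modulus}. As $\mathcal M$ is compact,
$\{\mu^n\}$ is exponentially tight \cite[Chapter 4]{FK}. Finally
$\sum_{k+l>L}\|J^n_{kl}\|\le2N^n(L,a)/n$, so Proposition \ref{prop:key} gives the
exponential tightness of $\{J^n\}$.
\end{proof}

We next replace sums over isolated pairs by continuous functionals of $\mu^n$. For
$s>0$ and $\mu\in\mathcal D$ define $u^s=(u^s_k)_{k\le L}$ by
\[
u_k^s(t)=\Gamma_{D_ks}*\mu_k(t-s)\quad(t\ge s),\qquad u^s_k(t)=0\quad(t<s).
\]
For $v\in\R_+^L$ write $|v|=\sum_{k\le L}v_k$. Let
$\zeta=(\zeta_{kl}(t,x,v))_{k,l\le L}$ be symmetric, bounded and continuous on
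$[0,T]\times\T\times\R_+^L$, and put
\[
\Psi^\zeta(\mu)=\frac12\sum_{k,l\le L}\iint\zeta_{kl}(t,x,u^s)\,K^a_{kl}\,
u_k^su_l^s\,e^{-a|u^s|}.
\]
This is a bounded continuous function on $\mathcal D$. We write
$\zeta_\alpha=\zeta_{kl}(t_m,x_\alpha,u^s(t_m,x_\alpha))$, where $u^s$ is computed
from $\mu^n$.

\begin{lemma}\label{lem:local}
Fix $L$ and $a$. For all $\delta,M>0$ there is $s_0>0$ such that, for every
$s\le s_0$ and every $\zeta$ as above with $|\zeta|\le1$,
\[
\limsup_n\frac1n\log\Pb\Big(\Big|\frac1n\sum_\alpha\zeta_\alpha p_\alpha
-\Psi^\zeta(\mu^n)\Big|>\delta\Big)\le-M.
\]
\end{lemma}

\begin{proof}
Constants in this proof depend on $L$ and $a$, but not on $s$ or $\zeta$. Steps
with $t_m<s$ contribute $O(s)$, so consider $t_m\ge s$. The weight $\zeta_\alpha$
is then an $\Fc_{t_m-s}$-measurable function of the cube and the two masses. For a
configuration $\omega$ of at most $n$ points with masses at most $L$, let
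$G_m(\omega)$ be the sum of $\zeta_\alpha p_\alpha/(n\tau)$ over the isolated pairs
of $\omega$. Adding or removing one point affects one cube, and so changes $G_m$ by
at most $C/n$.

Let $\omega_m$ be the configuration of small trees alive at time $t_m$. Let
$\hat\omega_m$ consist of the positions $X_\tr(t_m)$ of the small trees that are
alive at time $t_m-s$. The two differ by at most three points for each merger in
$(t_m-s,t_m]$. There are fewer than $n$ mergers in all, so
\[
\tau\sum_m|G_m(\omega_m)-G_m(\hat\omega_m)|\le C(s+\tau).
\]
Given $\Fc_{t_m-s}$, the points of $\hat\omega_m$ are independent. Let
$\bar G_m=\Eb[G_m(\hat\omega_m)\,|\,\Fc_{t_m-s}]$ and
$V_m=G_m(\hat\omega_m)-\bar G_m$. The bounded differences inequality gives
$\Eb[e^{\lambda V_m}|\Fc_{t_m-s}]\le e^{C\lambda^2/n}$ for all real $\lambda$.
Split the indices $m$ into residue classes modulo $\lceil s/\tau\rceil$. Each class
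has $O(1/s)$ elements, and within a class we may condition successively. H\"older's
inequality then gives $\Eb\exp(\lambda n\tau\sum_mV_m)\le e^{C\lambda^2ns}$. Hence
\[
\Pb\Big(\Big|\tau\sum_mV_m\Big|>\delta/2\Big)\le2e^{-c\delta^2n/s}.
\]

It remains to compute $\bar G_m$ for fixed $s$. The conditional densities of the
points are translates of the kernels $\Gamma_{D_ks}$, so they are uniformly bounded
and Lipschitz. Fix a cube with center $x$ and two of the points. The probability
that no other point falls in the cube is $e^{-a|u^s(t_m,x)|}+o(1)$. The two points
contribute the product of their densities at $x$, up to $o(1)$, times
$\int_{\square\times\square}p_{kl}$. Summing over pairs and cubes and using Lemma
\ref{lem:pair}(b), we get, uniformly in $m$ and in the configuration,
\[
\bar G_m=\frac12\sum_{k,l\le L}\int_\T\zeta_{kl}(t_m,x,u^s)K^a_{kl}u^s_ku^s_l
e^{-a|u^s|}\,dx+o(1),\qquad u^s=u^s(t_m,x).
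\]
So $\tau\sum_m\bar G_m$ is, up to $o(1)$, a Riemann sum for $\Psi^\zeta(\mu^n)$. By
\eqref{eq:modulus} the difference between the two is negligible.
\end{proof}

We now define the exponential martingales. For a small tree $\tr$ alive at time
$t_m$, let
\[
\mathcal E_{\tr,m}=\exp\Big(\int_{t_m}^{t_{m+1}}\xi_{|\tr|}(t,X_\tr)\cdot dX_\tr
-\int_{t_m}^{t_{m+1}}D_{|\tr|}|\xi_{|\tr|}(t,X_\tr)|^2\,dt\Big).
\]
The path $X_\tr$ is used for the whole step, even if the cluster merges earlier.
For an isolated pair $\alpha=\{\tr',\tr''\}$ of step $m$, let
$p^\xi_\alpha=\Eb[Y_\alpha\mathcal E_{\tr',m}\mathcal E_{\tr'',m}|\Fc_{t_m}]$. The
product of the two exponentials is bounded in $L^2$, and it is $1+O(\tau^{1/3})$
outside an event of probability $O(e^{-c\tau^{-1/3}})$. Hence
$p_\alpha^\xi=p_\alpha+o(\tau)$ uniformly. For a bounded continuous symmetric
function $z=(z_{kl}(t,x,v))\ge0$, put
\begin{equation}\label{eq:Z}
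Z^n=\prod_{m,\tr}\mathcal E_{\tr,m}\prod_\alpha
\frac{1+(z_\alpha-1)Y_\alpha}{1+(z_\alpha-1)p^\xi_\alpha}.
\end{equation}
By conditional independence, the product of the factors of step $m$ has conditional
mean one given $\Fc_{t_m}$. Thus $\Eb[Z^n|\Fc_0]=1$.

Let $\hat M^\xi$ be defined like $M^\xi$, but with ``alive at $s$'' replaced by
``alive at the start of the step containing $s$''. Each merger makes the two
indicators differ for at most three trees, during a time at most $\tau$. So
$M^\xi-\hat M^\xi$ has quadratic variation at most $C\tau/n$, and
\begin{equation}\label{eq:Mhat}
\sup_t|M^\xi_t-\hat M^\xi_t|\text{ is negligible},\qquad
\frac1n\sum_{m,\tr}\log\mathcal E_{\tr,m}=\hat M_T^\xi
-\int_0^T\lan D|\xi|^2,\mu^n\ran\,dt+O(\tau).
\end{equation}

\section{Large deviation upper bound}\label{sec:upper}

We prove that $I^-\ge I$. Fix $\pi=(\mu,J)$ with $I^-(\pi)<\infty$. By Lemma
\ref{lem:tight}, $\mu$ is continuous. Let $\varphi$ be bounded and continuous on
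$\N\times\T$, let $\phi$ be a test function, and let $\psi=(\psi_{kl}(t,x))$ be
continuous and symmetric with finitely many nonzero components. Define the
continuous function
\[
F(\pi)=\lan\varphi,\mu(0)\ran-\log\int e^{\varphi_1}f+\Lambda_T^\phi(\pi)
-\int_0^T\lan D|\nabla\phi|^2,\mu\ran\,dt+\frac12\lan\psi,J\ran .
\]
Take $\xi=\nabla\phi$ and $z=e^\psi$ in \eqref{eq:Z}, and let
$Z^n_0=\prod_i\big(e^{\varphi_1(x_i)}/\int e^{\varphi_1}f\big)$. The logarithm of
the second product in \eqref{eq:Z} is
\[
\sum_\alpha\psi_\alpha Y_\alpha-\sum_\alpha(e^{\psi_\alpha}-1)p_\alpha+o(n).
\]
Fix $\delta>0$ and $M>I^-(\pi)$. Choose $L$ large, then $a$ small, then $s$ small.
By \eqref{eq:flux}, Proposition \ref{prop:key}, \eqref{eq:ito}, Lemma
\ref{lem:local} and \eqref{eq:Mhat},
\[
\Big|\frac1n\log(Z^n_0Z^n)-F(\pi^n)+\Psi^{e^\psi-1}(\mu^n)\Big|\le\delta
\]
outside an event of probability at most $e^{-Mn+o(n)}$. Since $\Eb Z_0^nZ^n=1$,
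Chebyshev's inequality on small neighborhoods of $\pi$ gives
\begin{equation}\label{eq:cheb}
I^-(\pi)\ge F(\pi)-\Psi^{e^\psi-1}(\mu)-\delta .
\end{equation}

Let $u_k$ be the density of the absolutely continuous part of $\mu_k$. As $s\to0$,
$u^s_k\to u_k$ in measure on $[0,T]\times\T$. Indeed, the absolutely continuous
part converges in $L^1$, while the convolution of a singular measure with
$\Gamma_t$ tends to $0$ almost everywhere as $t\to0$. The function
$v_kv_le^{-a|v|}$ is bounded and continuous, so \eqref{eq:cheb} holds with $u$ in
place of $u^s$. Take first $\psi_{kl}=\psi_{lk}=-1$ for one pair $(k,l)$, with all
other components zero, and let $a\to0$. Fatou's lemma shows that $u_ku_l$ is
integrable. For general $\psi$ we may then let $a\to0$ by dominated convergence,
and $\delta\to0$. This gives
\[
I^-(\pi)\ge F(\pi)-\frac12\sum_{k,l}\iint(e^{\psi_{kl}}-1)K_{kl}u_ku_l.
\]
The right side is a sum of three terms, depending on $\varphi$, $\psi$ and $\phi$
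respectively, and we take the three suprema separately. The supremum over $\varphi$
shows that $\mu_1(0)$ is a probability measure and equals $R(\mu_1(0)\|f)$. The
supremum over $\psi$ shows that $J=j\,dt\,dx$ and equals the last term of
\eqref{eq:cost}. Finally, since the supremum over $\phi$ is finite, the Riesz
representation theorem provides $b$ such that
$\Lambda^\phi_T(\pi)=\int_0^T\lan b\cdot\nabla\phi,\mu\ran\,dt$ for all $\phi$, and
such that this supremum equals the middle term of \eqref{eq:cost}. As $\mu$ is
continuous, the identity extends from $T$ to all $t$. Hence
$\Theta=(\mu,b,j)\in\mathcal A$ and $I^-(\pi)\ge\Jc(\Theta)\ge I(\pi)$. \qed

\section{Large deviation lower bound}\label{sec:lower}

Call $\Theta\in\mathcal A$ \emph{regular} if, for some $L_1$, the following hold.
The functions $u_k$ and $b_k$ are smooth and vanish for $k>L_1$. Moreover
$u_1(0)>0$, $\sum_kk\|u_k(t)\|=1$ for all $t$, and $j_{kl}=z_{kl}K_{kl}u_ku_l$ with
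$z_{kl}=z_{lk}\ge0$ continuous on $[0,T]\times\T$. The next result is proved in
Section \ref{sec:approx}.

\begin{proposition}\label{prop:approx}
If $\Theta\in\mathcal A$ and $\Jc(\Theta)<\infty$, there are regular $\Theta^i$ such
that $\pi_{\Theta^i}\to\pi_\Theta$ and $\limsup_i\Jc(\Theta^i)\le\Jc(\Theta)$.
\end{proposition}

Since $I^+$ is lower semicontinuous, the bound $I^+\le I$ follows once we show
$I^+(\pi_\Theta)\le\Jc(\Theta)$ for regular $\Theta$. Fix such a $\Theta$, write
$\pi=(\mu,J)=\pi_\Theta$, and fix an open set $G\ni\pi$ and a small $\delta>0$. In
this section constants without subscripts may depend on $\Theta$, but not on
$\delta,L,a,s$. We use the entropy inequality
\begin{equation}\label{eq:entineq}
\Qb(E)\log\frac1{\Pb(E)}\le R(\Qb\|\Pb)+\log2 .
\end{equation}

\medskip\noindent{\it Step 1. Change of measure.}
The collisions are tilted only where the density is not too high. Let
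$A=1+\sup\sum_ku_k$, and let $\vartheta:\R_+\to[0,1]$ be Lipschitz, equal to $1$ on
$[0,A]$ and to $0$ on $[2A,\infty)$. For $L\ge L_1$ define
\[
\hat z_{kl}(t,x,v)=1+(z_{kl}(t,x)-1)\,\vartheta\Big(\sum_{i\le L_1}v_i\Big)
\quad\text{if }k,l\le L_1,
\]
and $\hat z_{kl}=1$ otherwise. By the convexity of $\ell$, for $k,l\le L_1$,
\begin{equation}\label{eq:convexl}
\ell(\hat z_{kl})K^a_{kl}v_kv_le^{-a|v|}\le\ell(z_{kl})K_{kl}v_kv_l\,
\vartheta\Big(\sum_{i\le L_1}v_i\Big).
\end{equation}
The right side is bounded and Lipschitz in $(v_i)_{i\le L_1}$, uniformly in
$L,a,s$. Let $\Qb^n$ have density $Z^n\prod_iu_1(0,x_i)/f(x_i)$ with respect to
$\Pb$, where $Z^n$ is built from $\xi_k=b_k/(2D_k)$ and $\hat z$.

Under $\Qb^n$, given $\Fc_{t_m}$, the isolated pairs and the remaining small alive
trees move independently during step $m$. A tree outside an isolated pair is a
diffusion with drift $b$. The law of a pair $\alpha$ has density
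$1+O(Y_\alpha+\tau)$ with respect to that of two independent such diffusions, and
$Y_\alpha$ has conditional mean $\hat z_\alpha p_\alpha+o(\tau)$. For a bounded
field $\xi'$ let $U=\int_{t_m}^{t_{m+1}}\xi'\cdot(dX_\tr-b\,dt)$. By H\"older's
inequality, the conditional mean of $U$ under $\Qb^n$ is $O(\tau^{5/4})$ and its
conditional second moment is $O(\tau)$. (Error terms that vanish with $n$ may depend
on $L$ and $a$.) Summing over trees and steps we obtain, in $L^1(\Qb^n)$,
\begin{equation}\label{eq:lln}
\hat M^{\xi'}_T-\int_0^T\lan\xi'\cdot b,\mu^n\ran\,dt\to0,\qquad
\frac1n\sum_\alpha\psi_\alpha(Y_\alpha-\hat z_\alpha p_\alpha)\to0
\end{equation}
for bounded continuous $\xi'$ and $\psi$. The relative entropy of the two Bernoulli
laws of $Y_\alpha$ is $\ell(\hat z_\alpha)p_\alpha+o(\tau)$. With \eqref{eq:Mhat}
this gives
\[
\frac1nR(\Qb^n\|\Pb)=R(u_1(0)\|f)+\Eb^{\Qb^n}\Big[\int_0^T
\Big\lan\frac{|b|^2}{4D},\mu^n\Big\ran dt
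+\frac1n\sum_\alpha\ell(\hat z_\alpha)p_\alpha\Big]+o(1).
\]
The last sum is at most a constant $C_{L,a}$ that does not depend on $s$. So Lemma
\ref{lem:local} can be transferred to $\Qb^n$ by \eqref{eq:entineq}. For $s$ small,
depending on $\delta,L,a$, we get
\begin{equation}\label{eq:entropy}
\frac1nR(\Qb^n\|\Pb)\le R(u_1(0)\|f)+\Eb^{\Qb^n}\Big[\int_0^T
\Big\lan\frac{|b|^2}{4D},\mu^n\Big\ran dt+\Psi^{\ell(\hat z)}(\mu^n)\Big]+\delta+o(1).
\end{equation}
By \eqref{eq:convexl} the right side is at most a constant $C_1$ that does not
depend on $\delta,L,a,s$.

We can now fix the parameters. Choose $L\ge L_1$ and $a\le\delta$ so that
Proposition \ref{prop:key} holds with $M=C_1/\delta$, and so that
$K_{kl}-K^a_{kl}\le\delta$ for $k,l\le L_1$. The parameter $s$ is chosen last, and
is as small as needed below. By \eqref{eq:entineq},
$\limsup_n\Qb^n(N^n\ge\delta n)\le\delta$.

\medskip\noindent{\it Step 2. Limit points.}
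By \eqref{eq:entineq}, negligible variables tend to $0$ in $\Qb^n$-probability, and
by Lemma \ref{lem:tight} the laws of $\pi^n$ under $\Qb^n$ are tight. Let
$(\tilde\mu,\tilde J)$ be a limit in law along a subsequence. Then $\tilde\mu$ is
continuous and $\tilde\mu(0)=\mu(0)$. By \eqref{eq:ito}, \eqref{eq:Mhat} and
\eqref{eq:lln}, it solves \eqref{eq:skel} with the drift $b$ and the flux
$\tilde J$. Duhamel's formula and the bound $\|\nabla\Gamma_t\|\le Ct^{-1/2}$ give,
for every $r\in(0,1\wedge T)$,
\begin{equation}\label{eq:duhamel}
\sum_{k\le L}\int_r^T\|\tilde\mu_k(t)-\Gamma_{D_kr}*\tilde\mu_k(t-r)\|\,dt
\le C_L\sqrt r .
\end{equation}
In particular $\tilde\mu_k(t)$, $k\le L$, has a density $\tilde u_k(t)$ for almost
every $t$.

Take finitely many symmetric continuous functions $\psi^i$ with $|\psi^i|\le1$. The
number $s_0$ in Lemma \ref{lem:local} does not depend on them, and a finite union
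of events costs nothing at the exponential scale. So \eqref{eq:flux},
\eqref{eq:lln}, \eqref{eq:entineq} and Lemma \ref{lem:local} give
\[
\limsup_n\Qb^n\Big(\max_i\Big|\frac12\lan\psi^i,J^n\ran
-\Psi^{\psi^i\hat z}(\mu^n)\Big|>C\delta\Big)\le C\delta,
\]
with $C$ independent of the family. Pass to the limit, and let the family increase
to a countable one that determines the total variation norm. Define
\[
F_{kl}(t,x,v)=\hat z_{kl}(t,x,v)K^a_{kl}v_kv_le^{-a|v|}\one_{\{k,l\le L\}} .
\]
We find that $\|\tilde J-F(t,x,\tilde u^s)\|\le C\delta$ with probability at least
$1-C\delta$. The function $F$ is Lipschitz in $v$, with a constant depending on $L$
and $a$ but not on $s$. By \eqref{eq:duhamel}, for $s$ small enough, we have on the
same event
\begin{equation}\label{eq:event}
\|\tilde J-\tilde j\|\le C\delta,\qquad\|\tilde u^s-\tilde u\|\le\delta,\qquad
\text{where }\tilde j=F(t,x,\tilde u).
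\end{equation}

\medskip\noindent{\it Step 3. Stability.}
We show that \eqref{eq:event} implies
\begin{equation}\label{eq:stab}
\sup_t\|\tilde\mu(t)-\mu(t)\|+\|\tilde J-J\|\le C\delta .
\end{equation}
The sign argument is of the kind used for uniqueness in \cite{BC,No1}. For
$k\le L_1$ let $e_k=\tilde u_k-u_k$ and $S_k=\operatorname{sgn}e_k$, and let
$S_k=0$ for $k>L_1$. Put $|e|=\sum_{k\le L_1}|e_k|$ and $E(t)=\int|e(t)|$. Kato's
inequality for the operators $\partial_t-D_k\Delta+\nabla\cdot(b_k\,\cdot)$ gives
\begin{equation}\label{eq:kato}
E(t)\le C\delta+\frac12\sum_{k,l}\int_0^t\!\!\int(S_{k+l}-S_k-S_l)
(\tilde j_{kl}-j_{kl}).
\end{equation}
Let $\varrho=|e|+\delta(1+|\tilde u|)$, so that $\int\varrho\le E+2\delta$.

Suppose first that $k,l\le L_1$. Where $|e|\le1$ we have $\hat z=z$ and
$|\tilde j_{kl}-j_{kl}|\le C\varrho$. Where $|e|>1$ we have
$j_{kl}\le C\le C\varrho$. If in addition $e_k\le0$, then
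$\tilde j_{kl}\le CA\tilde u_l\le C\varrho$, and similarly if $e_l\le0$. So the
bound $|\tilde j_{kl}-j_{kl}|\le C\varrho$ can fail only where $e_k,e_l>0$ and
$\tilde j_{kl}>j_{kl}$, and there $S_{k+l}-S_k-S_l\le-1$. In all cases
\[
(S_{k+l}-S_k-S_l)(\tilde j_{kl}-j_{kl})\le-|\tilde j_{kl}-j_{kl}|+C\varrho .
\]
If $k\le L_1<l\le L$, the integrand in \eqref{eq:kato} is
$-S_k\tilde j_{kl}\le CAl\tilde u_l$, by \eqref{eq:Kbounds}. Since the regular path
carries all its mass on $\{k\le L_1\}$,
\begin{equation}\label{eq:tailmass}
\sum_{l>L_1}l\|\tilde\mu_l(t)\|\le1-\sum_{k\le L_1}k\|\tilde u_k(t)\|\le L_1E(t).
\end{equation}
The terms with $k,l>L_1$ or $k\vee l>L$ vanish. Thus
\[
E(t)+\frac12\sum_{k,l\le L_1}\int_0^t\!\!\int|\tilde j_{kl}-j_{kl}|
\le C\delta+C\int_0^tE .
\]
Gronwall's lemma, \eqref{eq:tailmass} and continuity in time give the first half of
\eqref{eq:stab}, and the bound on $\tilde J_{kl}-J_{kl}$ for $k,l\le L_1$. The
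other components of $J$ vanish. Those of $\tilde J$ have total mass at most
$C\delta$, because \eqref{eq:number} holds for both paths.

\medskip\noindent{\it Step 4. Conclusion.}
For $\delta$ small, \eqref{eq:stab} implies $(\tilde\mu,\tilde J)\in G$. Hence
$\liminf_n\Qb^n(\pi^n\in G)\ge1-C\delta$. The functional inside the expectation in
\eqref{eq:entropy} is continuous and bounded by $C$. On the event \eqref{eq:event},
by \eqref{eq:convexl} and \eqref{eq:stab}, its value at $\tilde\mu$ exceeds the sum
of the last two terms of \eqref{eq:cost} by at most $C\delta$. So
$\limsup_n\frac1nR(\Qb^n\|\Pb)\le\Jc(\Theta)+C\delta$, and \eqref{eq:entineq} yields
\[
\liminf_n\frac1n\log\Pb(\pi^n\in G)\ge-\frac{\Jc(\Theta)+C\delta}{1-C\delta}.
\]
Letting $\delta\to0$ gives $I^+(\pi_\Theta)\le\Jc(\Theta)$. \qed

\section{Approximation by regular paths}\label{sec:approx}

In this section we prove Proposition \ref{prop:approx}. Put $w_k=b_ku_k$. Then
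\eqref{eq:skel} is linear in $(u,w,j)$, and the middle term of \eqref{eq:cost} is
$\sum_k\iint|w_k|^2/(4D_ku_k)$. Let $\Jc_L$ denote the cost with all sums
restricted to $k,l\le L$. The reaction cost is not convex, but
\begin{equation}\label{eq:split}
H(j|Ku_ku_l)=j\log\frac j{u_k}+j\log\frac j{u_l}-j\log j-j(1+\log K)+Ku_ku_l .
\end{equation}
By Lemma \ref{lem:apriori} and \eqref{eq:Kbounds}, all five terms are integrable
for the given triple, and $\iint u_k^2\le Ck^q$. The first two terms are jointly
convex, as are $|w|^2/u$ and the initial entropy. By Fatou's lemma,
$-\iint j\log j$ is upper semicontinuous under $L^1$ convergence. The last two
terms are continuous when $j$ converges in $L^1$ and $u$ converges in $L^2$. It
follows that the upper limit of $\Jc_L$, along each averaging procedure in Steps 1
and 3 below, is at most its value before averaging.

\medskip\noindent{\it Step 1. Truncation and smoothing.}
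Let $\theta_L=\sum_{k+l>L}\|j_{kl}\|$. By Lemma \ref{lem:apriori}(c),
\begin{equation}\label{eq:theta}
\theta_L\log L\to0 .
\end{equation}
Keep only the masses $k\le L$. Put $g_k=\sum_{l>L-k}j_{kl}$, and then replace
$j_{kl}$ by $0$ whenever $k+l>L$. Equation \eqref{eq:skel} holds for $k\le L$ with
the additional term $-g_k$ on the right, and $\sum_k\|g_k\|\le\theta_L$. By Lemma
\ref{lem:apriori}(a),
\[
\Jc_L\le\Jc(\Theta)+\frac12\sum_{k+l>L}\iint K_{kl}u_ku_l=\Jc(\Theta)+o(1)
\qquad(L\to\infty).
\]
Convolve $(u,w,j,g)$ in space with $\Gamma_\delta$. Extend the result to $t<0$ by
$u(t)=u(0)$, $w_k=D_k\nabla u_k(0)$ and $j=g=0$. This preserves the equation, and it
has finite cost per unit time because $u_1(0)$ is now smooth and positive. Next
convolve in time with a smooth probability density supported in $(h,2h)$. Choose
$\delta$, and then $h$, so small that $\Jc_L$ increases by at most $1/L$ and the
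path moves by at most $1/L$ in a fixed metric on $\mathcal X$.

We keep the notation $(u,w,j,g)$ for the result. All these functions are smooth,
$\sum_k\|g_k\|\le\theta_L$, and $\|u_k\|_{L^2}\le CL^q$. On $[0,h]$ we have
$j=g=0$, and $u_k=0$, $w_k=0$ for $k\ge2$.

\medskip\noindent{\it Step 2. Disposal of the surplus.}
The clusters removed by $g_k$ must be put back. We let them merge quickly with one
another, which keeps their density low. Let $\beta_m=(2^mL)^{2q+10}$ and
$m_0\in\N$. For $k\le L$ and $0\le m\le m_0$, let $v_{k,m}\ge0$ be the smooth
solution of
\[
\partial_tv_{k,m}=D_{2^mk}\Delta v_{k,m}+g_{k,m}-\beta_mv_{k,m}^2\one_{\{m<m_0\}},
\qquad v_{k,m}(0)=0,
\]
where $g_{k,0}=g_k$ and $g_{k,m+1}=\frac12\beta_mv_{k,m}^2$. These functions vanish
on $[0,h]$. Integration and the maximum principle give, for $m<m_0$,
\begin{equation}\label{eq:chain}
\|\beta_mv_{k,m}^2\|\le2^{-m}\|g_k\|,\quad
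\|\beta_mv_{k,m}^2\|_\infty\le2^{-m}\|g_k\|_\infty,\quad
\|v_{k,m_0}\|_\infty\le T2^{-m_0}\|g_k\|_\infty .
\end{equation}
Define
\[
U_l=u_l+\sum_{2^mk=l}v_{k,m},\qquad
\mathsf j_{ll}=j_{ll}+\sum_{2^mk=l,\ m<m_0}\beta_mv_{k,m}^2,\qquad
\mathsf j_{kl}=j_{kl}\quad(k\ne l).
\]
Then $(U,w,\mathsf j)$ solves \eqref{eq:skel} exactly. It involves only masses up
to $L_1=2^{m_0}L$, so it conserves mass. Also
$\sup_t\|U(t)-u(t)\|\le\theta_L$ and $\|\mathsf j-j\|\le2\theta_L$.

We estimate its cost. Since $U\ge u$, the diffusion term and the terms
$j_{kl}\log(j_{kl}/(K_{kl}u_ku_l))$ with $k\ne l$ do not increase. For $k=l$ we use
$U_l^2\ge u_l^2+\sum v_{k,m}^2$ and the log-sum inequality. Put
$\bar u=\sum_kk^{2/3}u_k$ and $\bar v=\sum_{k,m}(2^mk)^{2/3}v_{k,m}$. As
$K_{kl}\le C(kl)^{2/3}$, the cost of $(U,w,\mathsf j)$ is at most
\[
\Jc_L(u,w,j)+\sum_{k\le L,\ m<m_0}\|\beta_mv_{k,m}^2\|
\log^+\frac{\beta_m}{K_{2^mk,2^mk}}
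+C\big(\|\bar u\|_{L^2}+\|\bar v\|_{L^2}\big)\|\bar v\|_{L^2}.
\]
By \eqref{eq:Kbounds} and \eqref{eq:chain}, the sum is at most
$C\theta_L\sum_m2^{-m}\log(2^mL)$, which tends to $0$ by \eqref{eq:theta}. We have
$\|\bar u\|_{L^2}\le CL^{q+2}$. By \eqref{eq:chain},
$\|v_{k,m}\|_{L^2}\le C\beta_m^{-1/2}$ for $m<m_0$, and hence
\[
\|\bar v\|_{L^2}\le CL^{-q-3}+CL^2\,2^{-m_0/3}\max_k\|g_k\|_\infty .
\]
For $m_0$ large, depending on $L$ and $g$, the last term in the cost is therefore
$O(1/L)$. Thus, as $L\to\infty$, the path $(U,\mathsf j)$ converges to $\pi_\Theta$
and its cost is at most $\Jc(\Theta)+o(1)$.

\medskip\noindent{\it Step 3. Positivity.}
Let $(\mathsf c_k(t))_{k\le L_1}$ solve the spatially homogeneous version of
\eqref{eq:skel} with flux
$j^0_{kl}=K_{kl}\mathsf c_k\mathsf c_l\one_{\{k+l\le L_1\}}$ and
$\mathsf c_k(0)=\one_{\{k=1\}}$. This solution is smooth and conserves mass, and
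$\mathsf c_k(t)>0$ for $t>0$. For $\lambda\in(0,1)$ put
\[
(u',w',j')=(1-\lambda)(U,w,\mathsf j)+\lambda(\mathsf c,0,j^0).
\]
As $\lambda\to0$ this path converges to $(U,\mathsf j)$, and by \eqref{eq:split} the
upper limit of its cost is at most the cost of $(U,w,\mathsf j)$. It remains to
check that it is regular. For $t>0$ all $u'_k$ with $k\le L_1$ are positive, and
$u'_1$ is positive at $t=0$ as well. On $[0,h]$ we have $j'=\lambda j^0$, and
$u_k'=\lambda\mathsf c_k$, $w_k'=0$ for $k\ge2$. So $b_k=w_k'/u_k'$ is smooth, and
$z_{kl}=j'_{kl}/(K_{kl}u'_ku'_l)$ extends continuously to $t=0$. \qed

\section{Proof of Proposition \ref{prop:key}}\label{sec:keyproof}

Let $\Pb_0$ be the law of the system when $f\equiv1$. Since
$\Pb\le\|f\|_\infty^n\Pb_0$, it suffices to prove the proposition under $\Pb_0$.

Translating the initial positions of all leaves of a tree $\tr$ by the same vector
preserves $\Pb_0$ and all birth times in $\tr$, and it translates all paths in
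$\tr$. Consequently:
\begin{quote}
$(*)$ Given the birth times of all subtrees of $\tr$, the position of any subtree,
at a time after its birth that is determined by these birth times, is uniform on
$\T$.
\end{quote}
Let $\tr$ have parents $\tr',\tr''$ of masses $k,l$. The parents are independent,
and $B_{\tr'}$, $B_{\tr''}$ are independent of the birth times of the proper
subtrees of $\tr$. By $(*)$, the waiting time $W_\tr$ is independent of those birth
times and has the law of $W_{kl}$. By induction, \emph{the waiting times of all
subtrees of a family of disjoint trees are independent}.

By Lemma \ref{lem:pair}(a) with $\lambda=1$, we have $\Pb(W_{kl}\le T)\le C_L/n$ for
$k,l\le L$. There are at most $C_Ln^k$ trees of mass $k\le L$. Hence, for small
trees,
\begin{equation}\label{eq:first}
\Pb_0(\sigma_\tr\le T)\le C_Ln^{1-|\tr|},\qquad
\sum_{|\tr|\le L}\Pb_0(\sigma_\tr\le T)\le C_Ln .
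\end{equation}
We also use the following union bound (cf.\ \cite{ET}). Suppose that each event
$E_\tr$ depends only on the initial positions and Brownian motions belonging to
$\tr$ and its subtrees, and that $\sum_\tr\Pb_0(E_\tr)\le\theta n$. Then
\begin{equation}\label{eq:disjoint}
\Pb_0(E_\tr\text{ occurs for }i\text{ disjoint trees})\le\frac{(\theta n)^i}{i!}
\le\Big(\frac{e\theta n}i\Big)^i .
\end{equation}

Consider a merger that is not good, with tree $\tr$. If $W_\tr>\tau$, then both
parents are alive at the start of the step containing $\sigma_\tr$. So the merger
is of one of the following kinds.
\begin{enumerate}
\item[(i)] $|\tr|>L$.
\item[(ii)] $|\tr|\le L$, and either $W_\tr\le\tau$, or $W_\tr>\tau$ and the
parents do not succeed in the step containing $\sigma_\tr$.
\item[(iii)] $|\tr|\le L$, and at the start of the step containing $\sigma_\tr$ the
parents are alive and share their cube with a third small alive tree.
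\end{enumerate}
Let $N_1,N_2,N_3$ be the numbers of mergers of these kinds. We first choose $L$ to
control $N_1$, and then $a$ to control $N_2$ and $N_3$.

\medskip\noindent{\it Step 1. Large clusters.}
A \emph{forest} is a family of disjoint trees whose leaves cover $\{1,\dots,n\}$.
Its \emph{nodes} are the subtrees of its members, other than leaves. The trees alive
at time $T$ form a forest, whose nodes are the mergers. In this forest the waiting
times of the nodes containing a given leaf add up to at most $T$. Summing over the
leaves gives
\[
\sum_{\text{nodes }\tr}|\tr|W_\tr\le nT .
\]
Put $\kappa=(n\rho_n^d+L^{-1/3})^{-1}$. Bounding the term of the actual forest by
the sum over all forests, we obtain
\[
\kappa^{N_1}\le e^{nT}\sum_{\text{forests}}\ \prod_{\text{nodes }\tr}
\kappa^{\one_{\{|\tr|>L\}}}e^{-|\tr|W_\tr}.
\]
Within each forest the factors are independent. By Lemma \ref{lem:pair}(a) with
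$\lambda=|\tr|$, each has expectation at most $C/n$, where $C$ does not depend on
$L$. There are $(2k-3)!!\le2^{k-1}k!$ trees on $k$ given leaves, and each has $k-1$
nodes. By the exponential formula, for every $y>0$,
\[
\sum_{\text{forests}}\Big(\frac Cn\Big)^{\#\text{nodes}}
\le\frac{n!}{y^n}\exp\Big(y\sum_{k\ge1}\Big(\frac{2Cy}n\Big)^{k-1}\Big).
\]
The choice $y=n/(4C)$ shows that $\Eb_0\kappa^{N_1}\le e^{C'n}$, with $C'$
independent of $L$. Since $n\rho_n^d\to0$,
\begin{equation}\label{eq:N1}
\limsup_n\frac1n\log\Pb_0(N_1\ge\delta n)\le C'-\frac\delta3\log L .
\end{equation}

\medskip\noindent{\it Step 2. Unsuccessful parents.}
Let $\tr$ be small, with parents of masses $k,l$. Let $E_\tr$ be the event that
$\sigma_\tr\le T$ and that the alternative in (ii) holds. Both parents are born by
time $T$ with probability at most $C_Ln^{2-|\tr|}$. Independently of this,
$W_\tr\le\tau$ has probability $o(1/n)$, by Lemma \ref{lem:pair}(b). Given that both
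parents are born by time $t_m$, their positions at that time are independent and
uniform, by $(*)$. The conditional probability that they come into contact in step
$m$ without succeeding is therefore
\[
\Pb(W_{kl}\le\tau)-\int_{\T\times\T}p_{kl}\le(K_{kl}-K_{kl}^a+o(1))\frac\tau n .
\]
Summing over the $T/\tau$ steps and over $\tr$ gives
$\sum_\tr\Pb_0(E_\tr)\le\theta_an$ for large $n$, where $\theta_a\to0$ as $a\to0$
for fixed $L$. If $N_2\ge\delta n$, then at least $\delta n/L$ of these mergers have
the same mass, and their trees are disjoint. By \eqref{eq:disjoint},
\begin{equation}\label{eq:N2}
\lim_{a\to0}\limsup_n\frac1n\log\Pb_0(N_2\ge\delta n)=-\infty .
\end{equation}

\medskip\noindent{\it Step 3. Crowded cubes.}
For each merger $\tr$ of kind (iii), choose a third tree as in (iii) and call it the
witness of $\tr$. It is disjoint from $\tr$. If $N_3\ge\delta n$, then at least
$\delta n/L^2$ of these mergers have the same mass and have witnesses of the same
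mass. These mergers are disjoint from one another, and so are their distinct
witnesses. Color the leaves red or blue by independent fair coins. With probability
at least $4^{-L}$, a given merger is entirely red and its witness entirely blue. So
for some coloring at least $i=\lceil4^{-L}L^{-2}\delta n\rceil$ mergers have this
property.

It follows that there are a family $\Wc$ of disjoint small trees, all born by time
$T$, and $i$ further small trees, disjoint from one another and from $\Wc$, for each
of which the following event $E_\tr^\Wc$ occurs. The birth time $\sigma_\tr$ lies in
some step $m$, and the parents of $\tr$ are born by time $t_m$ and lie, at that
time, in a cube containing a member of $\Wc$ that is born by $t_m$.

Fix $\Wc$ and condition on the initial positions and Brownian motions belonging to
it. At each time $t_m$ the cubes containing members of $\Wc$ have total volume at
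most $n\eta^d\le a$. By $(*)$, for $\tr$ disjoint from $\Wc$, the conditional
probability of $E_\tr^\Wc$ is at most $a\Pb_0(\sigma_\tr\le T)$. By
\eqref{eq:first} and \eqref{eq:disjoint},
\[
\Pb_0(N_3\ge\delta n)\le\sum_\Wc\prod_{\tr\in\Wc}\Pb_0(\sigma_\tr\le T)\,
\Big(\frac{eC_Lan}i\Big)^i\le e^{C_Ln}\Big(\frac{eC_Lan}i\Big)^i .
\]
Thus \eqref{eq:N2} also holds for $N_3$. Together with \eqref{eq:N1}, this proves
Proposition \ref{prop:key} and completes the proof of Theorem \ref{thm:ldp}. \qed

\appendix
\section{Proof of Theorem \ref{thm:agg}}\label{sec:agg}

The LDP does not distinguish one cluster from $o(n)$ clusters. The next lemma
bridges this gap.

\begin{lemma}\label{lem:finish}
Let $q<1$. There is a constant $C$ such that, for all $h,\delta\in(0,1]$, uniformly
over initial configurations of total mass $n$ with at most $\delta n$ clusters,
\[
\Pb(\text{only one cluster is left at time }h)\ge
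\exp\Big(-Cn\delta\log\frac2{h\delta}-o(n)\Big).
\]
\end{lemma}

\begin{proof}
We repeatedly select disjoint pairs of clusters and follow their paths $X_\tr$ for a
fixed time. If $i$ of the pairs come into contact, then at least $i/2$ mergers take
place. By \eqref{eq:hit} and scaling, a pair at distance at most $r\ge\eps$, with
total diffusivity $D$, comes into contact within time $r^2/D$ with probability at
least
\begin{equation}\label{eq:lowerhit}
c(\eps/r)^{d-2}\quad(d\ge3),\qquad c/\log(2r/\eps)\quad(d=2).
\end{equation}

Suppose there are at most $m$ clusters, where $m=xn\ge n^{1-1/(2d)}$. We reduce
their number to $\frac{31}{32}m$ within time $hx/64$. As long as more than
$\frac{31}{32}m$ clusters remain, at least $m/4$ of them have mass at most $4/x$,
and hence diffusivity at least $cx^q$. Divide $\T$ into at most $m/8$ cubes of side
at most $Cm^{-1/d}$. Pairing these clusters within cubes gives
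$i=\lceil m/16\rceil$ disjoint pairs. By \eqref{eq:lowerhit}, each pair comes into
contact within time $\tau'=Cm^{-2/d}x^{-q}$ with probability at least
$p=cm^{1-2/d}/n$. We can repeat this $N=\lfloor hx/(64\tau')\rfloor$ times. The
lower bound on $m$ ensures that $N\ge1$ for large $n$, and $Np$ is of order
$hx^{1+q}$. Since $i$ contacts suffice, the reduction is achieved with probability
at least
\[
\Pb\big(\mathrm{Bin}(Ni,p)\ge i\big)\ge(Np)^ie^{-2Npi}\ge(chx^{1+q})^i .
\]
Apply this with $x=\delta,\frac{31}{32}\delta,\dots$. In total time at most $h/2$,
and with probability at least $\exp(-Cn\delta\log\frac2{h\delta})$, the number of
clusters falls to at most $n^{1-1/(2d)}$.

From then on, pair the $m$ remaining clusters arbitrarily, leaving out at most one,
and wait for a time $h'=ch/\log n$. A pair containing a cluster of mass $k$ comes
into contact with probability at least $n^{-C}\exp(-Ck^q/h')$. For $d\ge3$ this is
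the Gaussian lower bound for the transition density. For $d=2$ that bound brings the
pair within distance $1/n$ at time $h'/2$, after which we use \eqref{eq:lowerhit}.
By concavity, the sum of $k^q$ over the clusters is at most
$m^{1-q}n^q\le n^{1-(1-q)/(2d)}$. So all pairs come into contact with probability
$e^{-o(n/\log n)}$, and then at least $m/6$ mergers occur. After $O(\log n)$ such
rounds, which take time at most $h/2$, one cluster is left.
\end{proof}

Let $P_n$ be the probability in Theorem \ref{thm:agg}, and let $I_*$ be the infimum.
The sets $\{\|\mu(T)\|\le\delta\}$ are closed and $I$ has compact level sets. So
Theorem \ref{thm:ldp}, followed by $\delta\to0$, gives
$\limsup_n\frac1n\log P_n\le-I_*$. Lemma \ref{lem:finish} with $\delta=1$ then shows
that $I_*<\infty$, and the infimum is attained at some $\pi=(\mu,j\,dt\,dx)$.

Let $\delta_h=h+\|\mu(T-h)\|$. Since $\mu(T)=0$, \eqref{eq:number} gives
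$\|\mu(T-h)\|=\frac12\sum_{k,l}\int_{T-h}^T\int j_{kl}$. By Lemma
\ref{lem:apriori}(c), $\delta_h\log(1/h)\to0$ as $h\to0$. The set of paths
$\tilde\mu$ with $\|\tilde\mu(T-h)\|\le\delta_h$ contains a neighborhood of the
continuous path $\mu$. Theorem \ref{thm:ldp}, the Markov property at time $T-h$ and
Lemma \ref{lem:finish} give
\[
\liminf_n\frac1n\log P_n\ge-I_*-C\delta_h\log\frac2{h\delta_h}.
\]
The last term vanishes as $h\to0$.

Finally, suppose that $I_*=0$. Then $u_1(0)=f$ and
$\partial_tu_1=D_1\Delta u_1-Vu_1$, where $V=\sum_lK_{1l}u_l$ satisfies
$\|V(t)\|\le C$. For $\theta>0$ and $v=\Gamma_\delta*u_1$,
\[
\frac d{dt}\int\log(\theta+v)\ge-\int\frac{\Gamma_\delta*(Vu_1)}{\theta+v}.
\]
Integrating in time and letting $\delta\to0$ gives
$\int\log(\theta+u_1(T))\ge\int\log f-CT$ for every $\theta>0$. This contradicts
$u_1(T)=0$, so $I_*>0$. \qed

\end{document}
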